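\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\OO}{\mathscr{O}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{The Unirationality of Hurwitz Spaces of $6$-Gonal Curves\\ over the Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

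\begin{document}
\maketitle

\begin{abstract}
We prove that for every $g\geq 25$ the Hurwitz space of $6$-gonal curves of genus $g$ is unirational over every field, including fields of characteristic $2$, $3$ and $5$. One parametrization, defined over $\ZZ$, serves all characteristics and is separable in each of them. It comes from $E_8$-bundles on $\PP^1\times\PP^1$ with parahoric structure along three fibers. One ruling turns such a bundle into a sextic cover, and the other ruling provides the free parameters.
\end{abstract}

\noindent 2020 Mathematics Subject Classification: 14H10, 14M20, 14H51, 14D23, 14G17\\
Keywords and Phrases: Unirationality, Hurwitz space, wild ramification, parahoric bundles.

\section{Introduction}

Whether the general curve of given genus and gonality can be written down in terms of free parameters is one of the oldest questions about moduli of curves. We study it over an arbitrary field. Let
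\[
\HH(d,2g+2d-2)=\{C\xrightarrow{d:1}\PP^1 \text{ simple}\mid C \text{ smooth and connected of genus } g\}
\]
be the Hurwitz space, regarded as a stack over $\ZZ$. The target $\PP^1$ is fixed, and a cover is \emph{simple} if each geometric fiber has at least $d-1$ points. In characteristic $2$ all ramification of such a cover is wild. The geometric fibers of the Hurwitz space over $\Spec\ZZ$ are irreducible. This is classical in characteristic zero, is due to Fulton \cite{Fulton} in characteristic $p>d$, and to Christ, He and Tyomkin \cite{CHT} in general.

For $d\leq 5$ the complex Hurwitz spaces are unirational, see Segre \cite{Segre} and Arbarello and Cornalba \cite{AC}. The covers of these degrees can even be described by linear algebra over any base \cite{Casnati,Bhargava,LVW}. For $d=6$, Gei\ss{} \cite{Geiss} used liaison and a computer calculation to prove unirationality for $5\leq g\leq 28$ and $g=30,31,33,35,36,40,45$. His result holds in characteristic zero and outside an undetermined finite set of primes. The case of large genus is raised as an open problem in the introduction of \cite{LVW}. We settle it without excluding any prime.

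\begin{theorem}\label{main}
Let
\begin{equation}\label{genera}
g\geq 25\quad\text{or}\quad g=1,5,7,10,11,13,15,16,17,19,20,21,22,23.
\end{equation}
There are an open subscheme $S$ of an affine space over $\ZZ$, surjecting onto $\Spec\ZZ$, and a smooth morphism
\[
S\longrightarrow \HH(6,2g+10).
\]
Consequently, for every field $k$ the space $\HH(6,2g+10)_k$ is separably unirational over $k$.
\end{theorem}

The genera in (\ref{genera}) are those for which $g+5$ lies in the semigroup generated by $6$, $10$ and $15$.

The proof uses the stack $\MM$ of $E_8$-bundles on a second projective line $Y$, with suitable parahoric structure at three points. Over $\CC$, its general point has automorphism group $S_6$, by Borovik's discovery of a subgroup $A_5\times S_6$ of $E_8(\CC)$. We show that over $\ZZ$, away from codimension two in each fiber, $\MM$ is \'etale over the stack of sextic algebras. The finite group $A_5$ is not suited to the primes $2$, $3$ and $5$. We replace it by an \'etale chart of $\MM$ built from the Pfaffian description of quintic algebras.

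A rational curve in $\MM$ is a bundle on $\PP^1\times Y$. We parametrize such bundles by their jumping fibers for the projection to $Y$, together with gluing data. The analogous description of vector bundles on ruled surfaces is classical, see \cite{Brosius}. The regluing of a bundle by products of root subgroups is borrowed from the proof of uniformization in \cite{Heinloth}. No computer calculation is involved.

\begin{corollary}\label{cor}
For $g$ as in (\ref{genera}), the $6$-gonal locus in $M_g$ is unirational over every field $k$. If $k$ is infinite, the curves defined over $k$ are Zariski dense in it. Over an algebraically closed field of characteristic zero, $\HH(6,2g+10)$ is unirational for all $g\geq 5$.
\end{corollary}

Here the $6$-gonal locus is the closure of the image of $\HH(6,2g+10)$.

\section{Preliminaries}

We work with two projective lines over $\ZZ$. The line $X$, with coordinate $x$, is the target of our covers. The line $Y$, with coordinate $z$, carries the disjoint sections $y_2=0$, $y_3=1$ and $y_5=\infty$. We write $q:X\times Y\to Y$ for the projection.

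Let $G$ be the split group of type $E_8$ over $\ZZ$, with maximal torus $T$, Lie algebras $\fg\supset\ft$, roots $\Phi$, root subgroups $u_\gamma$ and Weyl group $W$. We identify both the characters and the cocharacters of $T$ with the unimodular root lattice $\Lambda$. Roots have square $2$, and
\begin{equation}\label{killing}
\sum_{\gamma\in\Phi}(\gamma,a)(\gamma,b)=60\,(a,b).
\end{equation}
Let $\mu$ be the fundamental coweight of the simple root that has coefficient $5$ in the highest root. Table \ref{table} gives the number of roots with each value of $(\gamma,\mu)$. Its last row will be used in Section \ref{sextic}.

\begin{table}[h]
\[
\begin{array}{c|rrrrrrrrrrr}
j=(\gamma,\mu)&-5&-4&-3&-2&-1&0&1&2&3&4&5\\ \hline
\text{roots}&4&10&20&30&40&32&40&30&20&10&4\\
d_j&-1&-1&-1&-1&-2&0&-1&-1&-1&-1&-1
\end{array}
\]
\caption{\label{table}The grading by $\mu$, and $d_j=\lfloor -j/2\rfloor+\lfloor j/3\rfloor+\lfloor j/5\rfloor$}
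\end{table}

A \emph{weight datum} is a triple $m=(m_2,m_3,m_5)$ with $m_n\in\frac1nW\mu+\Lambda$. It determines line bundles and root systems
\[
\LL_\gamma=\OO_Y\Bigl(\sum_{n=2,3,5}\lfloor(\gamma,m_n)\rfloor\,y_n\Bigr),\qquad
\Phi_n=\{\gamma\in\Phi\mid(\gamma,m_n)\in\ZZ\}.
\]
By Table \ref{table}, the systems $\Phi_2,\Phi_3,\Phi_5$ have $112$, $72$ and $40$ roots. Each has rank $8$, because the roots orthogonal to $\mu$ have rank $7$ and there is a root with $(\gamma,\mu)=n$.

Let $\GG_m$ be the Bruhat--Tits group scheme over $Y$ with torus $T$ and root groups $\LL_\gamma$. For its construction over $\ZZ$ see \cite[3.9.4]{BT}, \cite[\S4]{PZ} and \cite{Lourenco}. It is smooth and affine with connected fibers, and it equals $G$ away from the $y_n$. Over any field it is parahoric at $y_n$, and the reductive quotient of its fiber there has root system $\Phi_n$.

The group schemes of two weight data are conjugate near each $y_n$ by an element of the affine Weyl group. So each is the twist of the other by a torsor, and their stacks of torsors are isomorphic, compatibly with adjoint bundles. We denote this stack by $\MM$ and call its objects \emph{bundles}. A bundle on $X\times Y$ is the same as a morphism $X\to\MM$.

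\begin{proposition}\label{bun}
The stack $\MM$ is algebraic and smooth over $\ZZ$. For every algebraically closed field $k$, the stack $\MM_k$ is irreducible and $\Pic(\MM_k)\cong\ZZ$.
\end{proposition}

\begin{proof}
The first statement is \cite[Proposition 1]{Heinloth}. As $G$ is simply connected, $\MM_k$ is connected by \cite[Theorem 2]{Heinloth}. By \cite[Theorem 3]{Heinloth}, $\Pic(\MM_k)$ is an extension of $\ZZ$ by the product of the character groups of the fibers of $\GG_m$ at the $y_n$. These groups vanish since each $\Phi_n$ has rank $8$.
\end{proof}

\begin{proposition}\label{borovik}
The stack $\MM_\CC$ has an open point with automorphism group $S_6$.
\end{proposition}

\begin{proof}
By Borovik \cite{Borovik}, see also Cohen and Griess \cite{CG}, the group $G(\CC)$ has a subgroup $A\cong A_5$ whose centralizer is isomorphic to $S_6$. The centralizers of the standard generators of $A$, of orders $2,3,5$, therefore have dimensions adding up to $248$ \cite[1.3]{Lusztig}. There is only one triple of conjugacy classes of elements of these orders with this property \cite[1.10]{Lusztig}. The elements $\exp(2\pi i\,m_n)$ form such a triple, since their centralizers have dimensions $120$, $80$ and $48$.

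Let $\PP^1\to Y_\CC$ be the icosahedral $A$-cover, with ramification index $n$ over $y_n$. Then $\MM_\CC$ is the stack of $A$-equivariant $G$-bundles on $\PP^1$ with local types $\exp(2\pi i\,m_n)$, see \cite{BS,PR}. Hence the trivial bundle, with $A$ acting through $A\subset G(\CC)$, is a point of $\MM_\CC$. Its automorphism group is the centralizer of $A$. It is an open point because $H^1(\PP^1,\fg\otimes\OO)=0$.
\end{proof}

Let $\BB_d$ be the stack over $\ZZ$ of locally free algebras of rank $d$ whose geometric fibers are of the form $k^d$ or $k[\varepsilon]/(\varepsilon^2)\times k^{d-2}$. An open set of monic polynomials is a smooth atlas. So $\BB_d$ and its universal $d$-sheeted cover are smooth over $\ZZ$. Each geometric fiber of $\BB_d$ consists of the open point $BS_d$ and one point of codimension one. The morphism
\[
\iota:\BB_5\to\BB_6,\qquad R\mapsto R\times\OO,
\]
is \'etale, since it identifies $\BB_5$ with the \'etale locus of the universal cover of $\BB_6$.

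Let $L\subset G$ be the centralizer of $\mu$, and let $V\subset\fg$ be the sum of the root spaces with $(\gamma,\mu)=-1$. The derived group of $L$ is $SL_4\times SL_5$, and $V$ is the minuscule representation $\ZZ^4\otimes\bigwedge^2\ZZ^5$. Its relation to quintic algebras goes back to Wright and Yukie \cite{WY}, Casnati \cite{Casnati} and Bhargava \cite{Bhargava}.

\begin{proposition}\label{quintic}
Over $\ZZ$, the stack $\BB_5$ is an open substack of $[V/L]$.
\end{proposition}

\begin{proof}
Let $L'=\{(a,b)\in GL_4\times GL_5\mid\det(a)^2=\det(b)\}$ act on $\ZZ^4\otimes\bigwedge^2\ZZ^5$ by $\det(a)^{-1}a\otimes\bigwedge^2b$. An element of this module is an alternating $5\times5$ matrix of linear forms on $\PP^3$. By \cite[\S\S3--4]{LVW}, taking Pfaffians identifies an open substack of $[\ZZ^4\otimes\bigwedge^2\ZZ^5/L']$ with the stack of Gorenstein algebras of rank $5$ over $\ZZ$. The latter contains $\BB_5$ as an open substack.

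It remains to compare $L'$ with $L$. For each of them, the seven simple roots and the highest weight of the representation form a basis of the character lattice. For $L$ this is clear. For $L'$, the character lattice modulo the roots is $\ZZ^2/(8,-5)$, which is generated by the class $(-3,2)$ of the highest weight. So the root data are isomorphic, and the two minuscule representations correspond.
\end{proof}

Finally, we record the deformation theory of covers of the fixed line $X$.

\begin{proposition}\label{covers}
Let $k$ be algebraically closed and let $B$ be a smooth irreducible $k$-variety. Let $B\times X\to\BB_6$ be a family of generically \'etale covers $C_s\to X$ whose Kodaira--Spencer maps are surjective.
\begin{itemize}
\item[(a)] The family is versal at every point, and the general $C_s$ is smooth.
\item[(b)] If $C_s$ is smooth and connected of genus $g'$, then the cover has no infinitesimal automorphisms, and its space of first order deformations has dimension $2g'+10$.
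\end{itemize}
\end{proposition}

\begin{proof}
The map from the miniversal deformation ring to the power series ring $\widehat\OO_{B,s}$ is injective on cotangent spaces. Hence the former is a power series ring and the map is formally smooth.

\'Etale covers deform uniquely. Thus a deformation of $C_s\to X$ amounts to deformations of its completions at the finitely many points where it is not \'etale. With a local coordinate $x$ on $X$, such a completion has an equation $w^2+a(x)w+b(x)=0$. Deform it to
\[
F=w^2+a(x)w+b(x)+c_0+c_1x+c_2w.
\]
The equations $F=F_x=F_w=0$ determine the three parameters $c_i$ as functions of $x$ and $w$. So the generic member is smooth, in any characteristic. This proves (a).

In (b), the map $T_{C_s}\to T_X|_{C_s}$ is injective, and the first order deformations are the sections of its cokernel. This cokernel has length $12-(2-2g')$.
\end{proof}

\section{Sextic algebras from $E_8$-bundles}\label{sextic}

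We begin with the chart that controls $\MM$ in all characteristics.

\begin{proposition}\label{chart}
There is a representable \'etale morphism $\sigma:[V/L]\to\MM$ over $\ZZ$.
\end{proposition}

\begin{proof}
Since $-1\in W$, the triple $m=(-\mu/2,\mu/3,\mu/5)$ is a weight datum. For this datum, $\LL_\gamma$ depends only on $j=(\gamma,\mu)$. It is trivial for $j=0$ and has the degree $d_j$ listed in Table \ref{table}. The root groups with $j<0$ generate a unipotent subgroup $\NN$, and $\NN\rtimes L$ is a subgroup of $\GG_m$.

The group $\NN$ has a central filtration whose top quotient is $V\otimes\OO(-2)$ and whose other quotients are sums of copies of $\OO(-1)$. The latter have no cohomology. So the stack of $\NN$-torsors on $Y$ is the affine space $V\otimes H^1(\OO(-2))=V$. Consequently $[V/L]$ is the open substack of the stack of $\NN\rtimes L$-torsors on which the induced $L$-bundle is trivial on geometric fibers. Extension of the structure group defines $\sigma$. It is injective on automorphism groups, hence representable.

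Let $P'$ be an $\NN\rtimes L$-torsor in this substack and let $P=\sigma(P')$. The quotient $\ad P/\ad P'$ has a filtration by the $\LL_\gamma$ with $j>0$. These all have degree $-1$. Hence $H^i(\ad P')\to H^i(\ad P)$ is bijective for $i=0,1$. As both stacks are smooth over $\ZZ$, the morphism $\sigma$ is \'etale.
\end{proof}

Let $\MM^\circ=\sigma(\BB_5)$, an open substack of $\MM$.

\begin{theorem}\label{etale}
\begin{itemize}
\item[(a)] For every algebraically closed field $k$, the complement of $\MM^\circ_k$ in $\MM_k$ has codimension at least two.
\item[(b)] There is an \'etale morphism $\varphi:\MM^\circ\to\BB_6$ over $\ZZ$ with $\varphi\circ\sigma\cong\iota$. The automorphism group of the open point of $\MM_\CC$ acts on the six points of its algebra as the full symmetric group.
\end{itemize}
\end{theorem}

\begin{proof}
(a) The image of $BS_5$ is an open point $U_k$ of $\MM_k$. It is the classifying stack of a finite group, so every regular function on it is constant. Suppose that its complement contained two distinct prime divisors. Their classes in $\Pic(\MM_k)\cong\ZZ$ would satisfy a nontrivial relation, and this would give a nonconstant unit on $U_k$. So there is at most one point of codimension one outside $U_k$. Since $\sigma$ is \'etale, the image of the codimension one point of $\BB_{5,k}$ is such a point, and it lies in $\MM^\circ_k$.

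(b) Let $U_\QQ\subset\MM^\circ_\QQ$ be the image of $BS_5$. By Propositions \ref{bun} and \ref{borovik} we have $U_\CC=BS_6$. Over $\CC$, the representable morphism
\begin{equation}\label{sixsheets}
\sigma:BS_5\to U_\QQ
\end{equation}
is therefore induced by an injection $S_5\to S_6$. So (\ref{sixsheets}) is finite \'etale of degree $6$. The action of $S_6$ on the cosets of a subgroup of index $6$ is faithful, so it realizes all permutations of the six cosets.

In particular, $S_5$ fixes one coset and acts in the standard way on the other five. Thus the pullback of the cover (\ref{sixsheets}) to $BS_5$ is the disjoint union of the diagonal section and the universal quintic cover. This holds over $\CC$, and then over $\QQ$ because the universal quintic cover has no automorphisms.

Let $Z\to\MM^\circ$ be the normalization of $\MM^\circ$ in the cover (\ref{sixsheets}). Normalization commutes with \'etale base change, and the universal cover of $\BB_5$ is normal. Hence $\sigma^*Z$ is the disjoint union of $\BB_5$ and its universal cover. As $\sigma:\BB_5\to\MM^\circ$ is \'etale and surjective, $Z$ is finite and flat of degree $6$ and defines a morphism $\varphi:\MM^\circ\to\BB_6$ with $\varphi\circ\sigma\cong\iota$. It is \'etale because $\iota$ is.
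\end{proof}

\section{Gluing construction}

Fix $g$ as in (\ref{genera}) and write
\begin{equation}\label{semigroup}
g+5=15k_2+10k_3+6k_5,\qquad k_2,k_3,k_5\geq0.
\end{equation}
Fix a root $\alpha$. The group $W$ is transitive on roots, $(\gamma,\mu)$ takes all values from $-5$ to $5$, and $(\alpha,\cdot):\Lambda\to\ZZ$ is surjective. So we can choose a weight datum with
\[
(\alpha,m_n)=k_n/n\qquad(n=2,3,5).
\]
From now on we describe $\MM$ by this datum. Note that $\deg\LL_\alpha=\sum\lfloor k_n/n\rfloor\geq0$.

We write elements of the subgroup $SL_2\subset G$ belonging to $\alpha$ as matrices. For $f\in H^0(Y,\LL_\alpha)$, let $P_f$ be the bundle on $X\times Y$ obtained from the trivial bundles on $\{x\neq\infty\}$ and $\{x\neq0\}$ by the transition function
\[
\tau_f=\begin{pmatrix}x^{-1}&f\\0&x\end{pmatrix}.
\]
Our convention is that the transition function $x$ defines $\OO_X(1)$. We only allow sections $f$ that do not vanish at $y_2$. They form an open subscheme $F$ of an affine space, and $F$ surjects onto $\Spec\ZZ$.

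Let $Y_f\subset Y$ be the complement of $y_2,y_3,y_5$ and the zeros of $f$. The factorization
\begin{equation}\label{factor}
\tau_f=\begin{pmatrix}0&f\\-f^{-1}&x\end{pmatrix}\begin{pmatrix}1&0\\(fx)^{-1}&1\end{pmatrix}
\end{equation}
trivializes $P_f$ over $X\times Y_f$, and it does so in families over $F$.

Let $v_1,\dots,v_r:\mathbb{G}_a\to G$ be the root subgroups $u_\gamma$ together with their conjugates $u_{-\gamma}(1)\,u_\gamma\,u_{-\gamma}(-1)$. Their tangent vectors $\xi_1,\dots,\xi_r$ span $\fg$ over $\ZZ$, because the coroots span $\ft$. For an integer $e\geq0$ and parameters $t=(t_{ij})$ put
\[
h_t=\prod_{i=1}^r\ \prod_{j=-e}^{e}v_i(t_{ij}z^j).
\]
The construction has three steps.
\begin{enumerate}
\item Choose $f\in F$ and form $P_f$.
\item Cover $Y$ by $Y\smallsetminus\{y_2\}$ and $Y_f\cup\{y_2\}$, whose intersection is $Y_f$. Reglue the two corresponding pieces of $P_f$ by $h_t$, using the trivialization (\ref{factor}). This gives a bundle $P_s$ on $X\times Y$, where $s=(f,t)$.
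\item Regard $P_s$ as a morphism $X\to\MM$. If its image lies in $\MM^\circ$, compose it with $\varphi$ to obtain a cover $C_s\to X$ of degree $6$.
\end{enumerate}
The parameters $s$ range over an open subscheme $S_e=F\times\mathbb{A}^{r(2e+1)}$ of an affine space over $\ZZ$.

\begin{proposition}\label{cohomology}
Let $k$ be algebraically closed, $f\in F(k)$ and $\cA=\ad P_f$.
\begin{itemize}
\item[(a)] $H^2(\cA)=H^2(\cA\otimes\OO_X(-1))=0$.
\item[(b)] $\chi(\cA)=-(2g+10)$.
\item[(c)] For large $e$, the Kodaira--Spencer map $T_{(f,0)}S_{e,k}\to H^1(\cA)$ is surjective.
\end{itemize}
\end{proposition}

\begin{proof}
(a) The bundle $\cA$ is trivial over $X\times Y_f$. So the first direct images of both sheaves under $q$ have finite support, and the Leray spectral sequence gives the claim.

(b) The bundle $\cA$ has a filtration with quotients $\ft\otimes\OO$ and $\OO_X(-(\gamma,\alpha))\boxtimes\LL_\gamma$ for $\gamma\in\Phi$. Hence
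\[
\chi(\cA)=248+\sum_\gamma\deg\LL_\gamma-\sum_\gamma(\gamma,\alpha)\deg\LL_\gamma .
\]
Each pair $\pm\gamma$ outside $\Phi_n$ contributes $-1$ at $y_n$ to the first sum. So that sum is $-(64+84+100)=-248$.

For the second sum, let $\{\cdot\}$ denote the fractional part. The vector $\sum_\gamma\{(\gamma,m_n)\}\,\gamma$ is fixed by the reflections in $\Phi_n$. It vanishes because $\Phi_n$ has rank $8$. We may therefore drop the floor functions, and (\ref{killing}) and (\ref{semigroup}) give
\[
\sum_\gamma(\gamma,\alpha)\deg\LL_\gamma=60\sum_n(\alpha,m_n)=30k_2+20k_3+12k_5=2g+10.
\]

(c) Consider the exact sequence
\[
0\to H^1(Y,q_*\cA)\to H^1(\cA)\to H^0(Y,R^1q_*\cA)\to0 .
\]
We show that the parameters $t$ account for the left term and the parameters $f$ for the right term.

Compute $H^1(Y,q_*\cA)$ with the affine covering of step 2. The cocycles are the elements of $\fg\otimes\OO(Y_f)$, and those vanishing to high order at $y_2$ are coboundaries. So the cocycles $z^j\xi_i$ with $j\in\ZZ$ span $H^1(Y,q_*\cA)$, and finitely many of them suffice. They are the Kodaira--Spencer classes of the vectors $\partial/\partial t_{ij}$.

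Next, let $\cA_1=\OO_X(-2)\boxtimes\LL_\alpha\subset\cA$. The quotient $\cA/\cA_1$ has a filtration by line bundles of degree at least $-1$ on the fibers of $q$. This gives a surjection
\[
\LL_\alpha=R^1q_*\cA_1\to R^1q_*\cA .
\]
Let $\cA_2\supset\cA_1$ be the subbundle of $\cA$ with $\cA_2/\cA_1=\ft\otimes\OO$. By the formula for $\tau_f$, the connecting map $\ft\otimes\OO_Y\to R^1q_*\cA_1$ sends $H$ to $\pm\alpha(H)f$. The linear form $\alpha$ on $\ft_k$ is nonzero in every characteristic, as $\alpha$ is primitive in $\Lambda$. Thus $R^1q_*\cA$ is a quotient of the sheaf $\LL_\alpha/f\OO_Y$ of finite length.

Since $H^1(\OO_Y)=0$, it follows that $H^0(\LL_\alpha)=H^1(\cA_1)$ surjects onto $H^0(R^1q_*\cA)$. Finally, moving $f$ in the direction $f'$ has the Kodaira--Spencer class $x^{-1}f'\in H^1(\cA_1)$, and these classes fill $H^1(\cA_1)$.
\end{proof}

\section{Proof of the dominance}

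We first show that step 3 can be carried out for general parameters in every characteristic.

\begin{theorem}\label{versal}
For large $e$ there is an open subscheme $S\subset S_e$, surjecting onto $\Spec\ZZ$, over which the construction gives a family of smooth curves with simple covers $C_s\to X$. The induced morphism from $S$ to the stack of finite flat covers of $X$ is smooth.
\end{theorem}

\begin{proof}
Write $\cA_s=\ad P_s$. Let $S'_e\subset S_e$ be the set of points at which
\[
H^2(\cA_s)=H^2(\cA_s\otimes\OO_X(-1))=0
\]
and the Kodaira--Spencer map onto $H^1(\cA_s)$ is surjective. It is open by cohomology and base change. The images of the $S'_e$ in $\Spec\ZZ$ are open and increase with $e$. They cover $\Spec\ZZ$ by Proposition \ref{cohomology}. So we can fix $e$ such that $S'=S'_e$ surjects onto $\Spec\ZZ$.

Consider the evaluation morphism
\[
\mathrm{ev}:S'\times X\to\MM,\qquad(s,x)\mapsto P_s|_{\{x\}\times Y}.
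\]
The restriction map $H^1(\cA_s)\to H^1(\cA_s|_{\{x\}\times Y})$ is surjective because $H^2(\cA_s\otimes\OO_X(-1))=0$. Hence $\mathrm{ev}$ is smooth.

By Theorem \ref{etale}(a), the preimage of $\MM\smallsetminus\MM^\circ$ has codimension at least two in each geometric fiber $S'_k\times X$. Its image in $S'$ is therefore closed and contains no fiber $S'_k$. Moreover, the preimage of the open point of $\MM_k$ is dense in $S'_k\times X$. So the set $S''\subset S'$ of points for which $C_s\to X$ is defined and generically \'etale is open and surjects onto $\Spec\ZZ$.

Since $\varphi$ is \'etale, for $s\in S''$ the bundle $P_s$ and the cover $C_s\to X$ have the same infinitesimal deformations and infinitesimal automorphisms. Thus Proposition \ref{covers}(a) applies to each geometric fiber $S''_k$. The morphism from $S''$ to the stack of covers is smooth on these fibers, and hence smooth, as $S''$ is flat over $\ZZ$. By the same proposition, the open set $S\subset S''$ on which $C_s$ is smooth meets every fiber.
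\end{proof}

It remains to identify the curves that we have constructed.

\begin{theorem}\label{connected}
For every geometric point $s$ of $S$, the curve $C_s$ is connected of genus $g$.
\end{theorem}

\begin{proof}
The scheme $S$ is irreducible and the family of curves is smooth and proper. So it suffices to treat one point $s\in S(\CC)$.

Choose $x_0\in X$ outside the branch locus and put $Q=P_s|_{\{x_0\}\times Y}$. This is the open point of $\MM_\CC$. By Theorem \ref{etale}(b), the group $\Gamma=\Aut(Q)$ acts on the fiber $Z_Q$ of $C_s$ over $x_0$ as the full symmetric group. The connected components of $C_s$ define a partition $\Pi$ of $Z_Q$. We claim that $\Pi$ is invariant under $\Gamma$.

Let $\Sigma=Y\smallsetminus Y_f$, a finite set. Let $\mathrm{Gr}$ be the ind-scheme of bundles on $Y$ equipped with an isomorphism to $Q$ over $Y_f$. It is a product of affine flag varieties, one for each point of $\Sigma$, see \cite[\S2]{Heinloth}. The group
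\[
K=\prod_{y\in\Sigma}\Aut\bigl(Q|_{\Spec\widehat\OO_{Y,y}}\bigr)
\]
acts on $\mathrm{Gr}$ and fixes the base point $Q$. It is an inverse limit of connected algebraic groups, because $\GG_m$ is smooth with connected fibers. Its subgroup $\Gamma$ acts by changing the isomorphism to $Q$ and keeping the underlying bundle.

The bundle $P_s$ is trivial over $X\times Y_f$. So there is a unique isomorphism $P_s\cong q^*Q$ over $X\times Y_f$ that is the identity along $x_0$. It lifts $X\to\MM$ to a morphism $c:X\to\mathrm{Gr}$ with $c(x_0)=Q$. The translates $\kappa\circ c$, for $\kappa\in K$, form a family parametrized by a connected algebraic quotient $\overline K$ of $K$. Those whose image in $\MM$ lies in $\MM^\circ$ form a nonempty open subset of $\overline K$, which is therefore connected.

Over this subset we get a flat family of covers of $X$, all with the same fiber $Z_Q$ over $x_0$. These covers are generically \'etale, hence reduced. So the Stein factorization of the family is \'etale, and the partition of $Z_Q$ by connected components is constant, equal to $\Pi$. For $\gamma\in\Gamma$, the translate $\gamma\circ c$ gives the cover $C_s$ again, with its fiber over $x_0$ relabeled by $\gamma$. Hence $\gamma\Pi=\Pi$, as claimed.

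It follows that $\Pi$ has either one block or six. In the second case $C_s\to X$ is the trivial cover, which has no deformations. But its space of first order deformations is $H^1(\cA_s)$, of dimension at least $-\chi(\cA_s)=2g+10$ by Proposition \ref{cohomology}(b). So $C_s$ is connected, say of genus $g'$. By Proposition \ref{covers}(b) we have $h^0(\cA_s)=0$ and $h^1(\cA_s)=2g'+10$. Together with $h^2(\cA_s)=0$ this gives $g'=g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Theorems \ref{versal} and \ref{connected} give the smooth morphism $S\to\HH(6,2g+10)$. For any field $k$, the scheme $S_k$ is a nonempty open subset of an affine space over $k$. Its image in $\HH(6,2g+10)_k$ is open, and it is dense because the Hurwitz space is geometrically irreducible \cite{Fulton,CHT}. A smooth dominant morphism is separable. This proves the theorem.

Composing with the map to $M_g$ gives the first statement of the corollary. The second holds because $S(k)$ is dense in $S_k$ when $k$ is infinite. The genera $g\geq5$ missing from (\ref{genera}) are $6,8,9,12,14,18$ and $24$, and in characteristic zero these are covered by \cite{Geiss}.
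\end{proof}

\begin{remark}
The construction needs $\LL_\alpha$ to have a nonzero section, and this is exactly condition (\ref{semigroup}). We therefore do not obtain the statement in all characteristics for the seven genera just listed. For them, \cite{Geiss} gives unirationality over algebraically closed fields of all but finitely many characteristics.
\end{remark}

\end{document}
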